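\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{conjecture}{Conjecture}[section]
\numberwithin{equation}{section}

\begin{document}

\title[The stability threshold of hypersurfaces]{The optimal Moser-Trudinger constant, Eckardt points and the stability threshold of hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the smallest stability threshold of a smooth hypersurface whose dimension is large compared with its degree. If $X\subset\PP^{n+1}$ has degree $d\geq 3$ and $n\geq e^{15d^3}$, then $\delta(X,\cO(1))\geq n(n+1)/(n+d-1)$, with equality exactly when $X$ has an Eckardt point. The same statement holds for the local threshold at each point, with an explicit gap away from Eckardt points. As a consequence we find the optimal exponent in the Moser-Trudinger inequality on every such hypersurface with an Eckardt point, in particular on the Fermat hypersurface.
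\end{abstract}

\maketitle

{\footnotesize \tableofcontents}

\section{Introduction}

The K\"ahler-Einstein problem on a Fano manifold $X$ is governed by the exponent allowed in the Moser-Trudinger inequality. For a K\"ahler form $\omega\in 2\pi c_1(X)$ of volume $V$ and for $\beta>0$, consider the functional on K\"ahler potentials
\begin{equation}
F_{\omega,\beta}(u)=J_\omega(u)-\frac1V\int_X u\,\omega^n-\frac1\beta\log\frac1V\int_X e^{-\beta u}\omega^n,
\end{equation}
where $J_\omega$ is the Aubin-Yau functional. Song and Wang \cite{SW} showed that $F_{\omega,\beta}$ is bounded below for $\beta<R(X)$ and unbounded below for $R(X)<\beta<1$. Here $R(X)$ is the greatest Ricci lower bound \cite{T,Sz}, which was computed for toric manifolds by Li \cite{Li}. Since $R(X)\leq 1$, it does not detect the optimal exponent when that exponent exceeds $1$. The invariant that does detect it was introduced in \cite{FO,BJ}.

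\begin{definition}
Let $L$ be an ample line bundle on a projective manifold $X$, and put $N_k=h^0(X,kL)$. For a prime divisor $E$ over $X$, let $A(E)$ be its log discrepancy and let
$$S(E)=\lim_{k\to\infty}\frac{1}{kN_k}\max\sum_{i=1}^{N_k}\ord_E(h_i),$$
where the maximum is over all bases $\{h_i\}$ of $H^0(X,kL)$. The stability threshold is
$$\delta(X,L)=\inf_E\frac{A(E)}{S(E)}.$$
The local threshold $\delta_x(X,L)$ is the same infimum over those $E$ whose center contains $x$. If $X$ is Fano, we write $\delta(X)=\delta(X,-K_X)$.
\end{definition}

One has $R(X)=\min\{1,\delta(X)\}$ by \cite{BBJ,CRZ}. K. Zhang \cite{Z} proved that $\delta(X)$ is the supremum of all $\beta$ for which $F_{\omega,\beta}$ is bounded below. So finding the optimal Moser-Trudinger constant means computing $\delta(X)$. When $\delta(X)>1$ there are no vector fields to reduce the problem, and all valuations have to be estimated.

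The basic examples are the smooth hypersurfaces $X\subset\PP^{n+1}$ of degree $d$, with $L=\cO_X(1)$. Most of the work on them concerns the inequality $\delta(X)>1$, which is expected for $3\leq d\leq n+1$ \cite[Problem 6]{XZ}. It was proved for Fano index $r=n+2-d$ equal to one by Fujita \cite{Fu}, and for $r=2$ or $n\geq r^3$ by Abban and Zhuang \cite{AZ1,AZ2}. For cubics it follows from \cite{SS} and the recent preprint \cite{OA}. Quartics are studied in \cite{LX}, which also surveys the known cases.

Much less is known about the value of the threshold. A point $x\in X$ is an \emph{Eckardt point} if some hyperplane section of $X$ is a cone with vertex $x$. The closest result to ours is due to Abban and Zhuang \cite{AZ1}. They showed that $\delta_x(X,L)=n(n+1)/(n+d-1)$ at an Eckardt point, assuming that the base of the cone is $K$-semistable if it is Fano. They also showed that Eckardt points are the worst points of a cubic surface. Eckardt points are likewise extremal for the log canonical thresholds of hyperplane sections \cite{CP,dFEM}. This leads to the following conjecture.

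\begin{conjecture}\label{conj}
Let $X\subset\PP^{n+1}$ be a smooth hypersurface of degree $3\leq d\leq n+1$. Then $\delta_x(X,L)\geq n(n+1)/(n+d-1)$ for all $x\in X$, and equality holds only at Eckardt points.
\end{conjecture}

Our main result proves it in every degree, for all but finitely many dimensions.

\begin{theorem}\label{main1}
Let $X\subset\PP^{n+1}$ be a smooth hypersurface of degree $d\geq3$, with $n\geq e^{15d^3}$, and let $x\in X$.
\begin{enumerate}
\item If $x$ is an Eckardt point, then
$$\delta_x(X,L)=\frac{n(n+1)}{n+d-1},$$
and the infimum is attained by the blow-up of $x$.
\item If $x$ is not an Eckardt point, then
$$\delta_x(X,L)\geq\frac{(n+\epsilon)(n+1)}{n+\epsilon+d-1}>\frac{n(n+1)}{n+d-1},\qquad \epsilon=\frac1{2d}.$$
\end{enumerate}
In particular $\delta(X,L)\geq n(n+1)/(n+d-1)$, with equality if and only if $X$ has an Eckardt point.
\end{theorem}

No generality assumption is made on $X$. The restriction on $n$ comes from the method, and we do not prove Conjecture \ref{conj} in the remaining dimensions. To state the analytic form of the theorem, put
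\begin{equation}
\beta_{n,d}=\frac{n(n+1)}{(n+d-1)(n+2-d)}=1+\frac{(d-1)(d-2)}{(n+d-1)(n+2-d)}.
\end{equation}

\begin{theorem}\label{main2}
Let $X$ be as in Theorem \ref{main1} and let $\omega\in2\pi c_1(X)$ be a K\"ahler form.
\begin{enumerate}
\item For $0<\beta<\beta_{n,d}$ there is $C_\beta>0$ such that every K\"ahler potential $u$ satisfies
$$\int_Xe^{-\beta u}\omega^n\leq C_\beta\, e^{\beta J_\omega(u)-\frac{\beta}{V}\int_Xu\,\omega^n}.$$
\item The inequality fails for every $\beta>\beta_{n,d}$ if and only if $X$ has an Eckardt point. In particular, $\beta_{n,d}$ is the optimal exponent on the Fermat hypersurface.
\end{enumerate}
\end{theorem}

Since $\beta_{n,d}>1$, these hypersurfaces have $R(X)=1$ and carry K\"ahler-Einstein metrics. Theorem \ref{main1} measures how far they are from being unstable: in the worst case $\delta(X)-1$ is of order $n^{-2}$. The following elementary bound shows that it is never of larger order than $n^{-1}$.

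\begin{proposition}\label{upper}
Let $X\subset\PP^{n+1}$ be a smooth hypersurface of degree $3\leq d\leq n$, and let $\sigma_d=1+\frac12+\dots+\frac1{d-1}$. Then $\delta(X,L)\leq n(n+1)/(n+\sigma_d)$.
\end{proposition}

We now describe the proof of Theorem \ref{main1}. A divisor over $X$ gives a polydisc in $X$ over the field of Puiseux series, which we call a chart. Unlike a divisor, a chart can be shrunk towards its origin. If the chart is nonlinear in many directions, a convexity estimate shows that shrinking it only makes the desired inequality harder. So it suffices to treat charts that are nonlinear in a bounded number of directions. For such a chart we find a line that has contact of order exactly $d$ with $X$ and follows the chart to that order. The Wronskian of $H^0(X,kL)$ along this line is triangular, and it bounds $S$ with the sharp constant. The remaining nonlinearity produces a definite gain, which absorbs the errors when $n$ is large.

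Several ingredients have earlier sources. Bounding orders of vanishing by determinants of jets is classical in Diophantine approximation; see for instance \cite{FW}. Lemma \ref{forms} combines Birch's use of the singular locus of a form \cite{Bi} with a count of linear subspaces in the manner of \cite{HMP}. Lemma \ref{sop} is a form of an estimate of Evertse and Ferretti \cite{EF}. We also use Okounkov bodies of semigroups \cite{KK} and Pr\'ekopa's theorem \cite{Pr}.

\bigskip

\section{Charts and the stability threshold}

Throughout, $N=n+2$ and $X=\{f=0\}\subset\PP^{n+1}$ is smooth of degree $d\geq3$. We write
$$H_k=H^0(X,kL)=\CC[x]_k/f\,\CC[x]_{k-d},\qquad N_k=\dim H_k=\frac{d}{n!}k^n+O(k^{n-1}).$$

\subsection{Power series over the Puiseux field}

Let $K=\bigcup_q\CC((t^{1/q}))$. This field is algebraically closed. Let $v$ be its valuation, with $v(t)=1$, and let $\cO$ be its valuation ring. Put
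$$\cB^\circ=\bigcup_q\CC[[t^{1/q}]][[z_1,\dots,z_n]],\qquad \cB=\cB^\circ[t^{-1}].$$
For $\psi\in\cB$, let $v(\psi)$ be the least valuation of a coefficient of $\psi$. Then $v(\psi\psi')=v(\psi)+v(\psi')$. A bar denotes reduction modulo the maximal ideal of $\cO$, so $\bar\psi\in\CC[[z]]$ for $\psi\in\cB^\circ$.

A tuple in $\cB^\circ$ is \emph{orthonormal} if its reductions are linearly independent. Every finite dimensional $K$-subspace $U\subset\cB$ has an orthonormal basis, by Gaussian elimination with pivots of least valuation. The orthonormal bases are exactly the $\cO$-bases of $U\cap\cB^\circ$. The reduction $\overline U\subset\CC[[z]]$ of $U\cap\cB^\circ$ has the same dimension as $U$.

For a basis $\mathbf h$ of $U$, let $W(\mathbf h)$ be the least valuation of a maximal minor of the matrix of coefficients of $\mathbf h$. If $\mathbf h=M\boldsymbol\psi$ with $\boldsymbol\psi$ orthonormal, then
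\begin{equation}\label{Wdet}
W(\mathbf h)=v(\det M).
\end{equation}
The minimum is attained by a set of monomials precisely when the corresponding minor of $\overline{\boldsymbol\psi}$ is nonzero.

\subsection{Charts}

\begin{definition}
A chart is a vector $\varphi\in(\cB^\circ)^N$ such that $f(\varphi)=0$, $\overline{\varphi(0)}\neq0$, and the vectors $\varphi(0),\partial_1\varphi(0),\dots,\partial_n\varphi(0)$ are linearly independent over $K$. Its center is the point $[\overline{\varphi(0)}]\in X$. We put $\epsilon(\varphi)=0$ if the center is an Eckardt point, and $\epsilon(\varphi)=1/(2d)$ otherwise.
\end{definition}

The variables $z$ of a chart are formal coordinates on the integral variety $X_K$ at the point $[\varphi(0)]$. Hence $g\mapsto g(\varphi)$ embeds $H_k\otimes K$ in $\cB$. We denote the image by $H_k(\varphi)$. The vectors $\varphi(0),\partial_i\varphi(0)$ span the kernel of $df$ at $\varphi(0)$. So there is a unique $a\in K^*$ with
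\begin{equation}\label{defA}
\det\big(\varphi(0),\partial_1\varphi(0),\dots,\partial_n\varphi(0),\xi\big)=a\cdot df_{\varphi(0)}(\xi)\quad\text{for all }\xi\in K^N.
\end{equation}

\begin{definition}
We put $A(\varphi)=v(a)$. If $\mathbf h$ is an $\cO$-basis of $H_k\otimes\cO$, we put
$$W_k(\varphi)=W(\mathbf h(\varphi)),\qquad S(\varphi)=\limsup_{k\to\infty}\frac{W_k(\varphi)}{kN_k}.$$
The corank $b(\varphi)$ is the dimension of the space of elements of $\overline{H_1(\varphi)}$ that vanish to order at least two at $z=0$.
\end{definition}

Since $\dim\overline{H_1(\varphi)}=n+2$, we always have $b(\varphi)\geq1$. The quantities $A$, $W_k$ and $b$ are unchanged by each of the following operations:
\begin{enumerate}
\item a change of the coordinates $x$ by an element of $GL_N(\cO)$;
\item multiplication of $\varphi$ by a unit of $\cB^\circ$;
\item a substitution $z\mapsto z'(z)\in(\cB^\circ)^n$ with $z'(0)=0$ and $dz'(0)\in GL_n(\cO)$.
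\end{enumerate}
After the first operation $f$ has coefficients in $\cO$, and its reduction $\bar f$ still defines $X$, in new coordinates.

\begin{lemma}\label{divisor}
Let $E$ be a prime divisor over $X$. There is a chart $\varphi$, centered at a general point of the center of $E$, with $A(\varphi)=A(E)$ and $S(\varphi)=S(E)$.
\end{lemma}

\begin{proof}
Let $E$ lie on a smooth birational model $Y\to X$. Choose coordinates $z$ at a general point of $E$, with $E=\{z_1=0\}$. The map $Y\to X$ is given there by a vector $\Phi(z)$ of power series with $\Phi(0)\neq0$. We have
$$\det(\Phi,\partial_1\Phi,\dots,\partial_n\Phi,\xi)=a(z)\,df_\Phi(\xi),$$
where $a(z)$ is the Jacobian of $Y\to X$ up to a unit. Thus $a(z)$ is $z_1^{A(E)-1}$ times a unit. Put
$$\varphi(z)=\Phi\big(t(1+z_1),z_2,\dots,z_n\big).$$
This is a chart, and $A(\varphi)=v(t\,a(t,0,\dots,0))=A(E)$.

Choose a basis $\{h_i\}$ of $H_k$ compatible with the filtration by $\ord_E$. Write $h_i(\Phi)=z_1^{m_i}(h_i^0(z_2,\dots,z_n)+O(z_1))$. The series $h_i^0$ with a given value of $m_i$ are linearly independent. The reduction of $t^{-m_i}h_i(\varphi)$ is $(1+z_1)^{m_i}h_i^0$, so these elements are orthonormal. By \eqref{Wdet}, $W_k(\varphi)=\sum m_i$, which is the maximum in the definition of $S(E)$.
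\end{proof}

Most of the paper is devoted to the following inequality.

\begin{theorem}\label{chartthm}
If $n\geq e^{15d^3}$, then every chart satisfies
\begin{equation}\label{goal}
(n+1)S(\varphi)\leq\Big(1+\frac{d-1}{n+\epsilon(\varphi)}\Big)A(\varphi).
\end{equation}
\end{theorem}

\bigskip

\section{Reduction to bounded corank}

We put $b_0=e^{14d^2}$, and write $|\alpha|=\sum\alpha_i$ for $\alpha\in\RR^n_{\geq0}$.

\subsection{A barycenter estimate}

\begin{lemma}\label{convex}
Let $\Delta\subset\RR^n_{\geq0}$ be a convex body with $n!\Vol(\Delta)\geq3$. Suppose that $\Delta$ contains $b\geq b_0$ distinct lattice points $\alpha^1,\dots,\alpha^b$ with $|\alpha^i|\geq2$. Then the average of $|\alpha|$ over $\Delta$ is at least $(n+d-1)/(n+1)$.
\end{lemma}

\begin{proof}
Let $C=\{(x_0,\alpha)\mid x_0>0,\ \alpha\in x_0\Delta\}$ be the cone over $\Delta$. The measure $e^{-x_0}dx_0\,d\alpha$ gives it mass $n!\Vol(\Delta)\geq3$. Let $\mathsf P$ be the normalized measure on $C$, let $\mathsf E$ be its expectation, and put $u=x_0-|\alpha|$. Integrating over the whole orthant, we get
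\begin{equation}\label{orthant}
\mathsf P(u\geq a,\ \alpha\geq\gamma)\leq\tfrac13e^{-a-|\gamma|}\qquad(a\in\RR,\ \gamma\in\RR^n_{\geq0}),
\end{equation}
where $\alpha\geq\gamma$ is meant coordinatewise. If $m$ is the average of $|\alpha|$ over $\Delta$, then $\mathsf E(u)=(n+1)(1-m)$. Suppose that the lemma fails, so that $\mathsf E(u)>2-d$. We derive two incompatible estimates for $F(a)=\mathsf P(u\leq a)$.

\medskip
\noindent{\it Step 1.} By \eqref{orthant}, $\mathsf E(u^+)\leq1/3$ and $F(1)\geq5/6$. Hence $\mathsf E(u^-)<d$, and Markov's inequality gives $F(-3d)\leq1/3$. Marginals of log-concave functions are log-concave \cite{Pr}, so $F$ is log-concave. Therefore
$$F\big(1-(j+1)(3d+1)\big)\leq\tfrac13\big(\tfrac25\big)^j\qquad(j\geq0).$$
Put $\lambda=3d+\log b$. Then $\lambda\geq 3d+14d^2\geq(4d+1)(3d+1)$. Taking $j=4d$ and using $(2/5)^4<e^{-3}$, we obtain
\begin{equation}\label{tail}
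F(1-\lambda)<\tfrac13e^{-3d}.
\end{equation}

\medskip
\noindent{\it Step 2.} The set $G=C\cap\{-3d\leq u\leq1\}$ has $\mathsf P(G)\geq1/2$. Its translates $G_i=G+\lambda(1,\alpha^i)$ lie in $C$, and $\mathsf P(G_i)=e^{-\lambda}\mathsf P(G)$. On $G_i$ we have
$$\alpha\geq\lambda\alpha^i,\qquad -3d-\lambda(|\alpha^i|-1)\leq u\leq1-\lambda.$$
Let $i\neq j$, with $|\alpha^i|\leq|\alpha^j|$. The coordinatewise maximum $\gamma$ of $\alpha^i$ and $\alpha^j$ has $|\gamma|\geq|\alpha^i|+1$, and $\alpha\geq\lambda\gamma$ on $G_i\cap G_j$. So \eqref{orthant} gives $\mathsf P(G_i\cap G_j)\leq\frac13e^{3d-2\lambda}$. By inclusion and exclusion,
$$F(1-\lambda)\geq\mathsf P\Big(\bigcup_iG_i\Big)\geq\frac b2e^{-\lambda}-\frac{b^2}{6}e^{3d-2\lambda}=\frac13e^{-3d}.$$
This contradicts \eqref{tail}.
\end{proof}

Order the monomials in $z$ first by degree and then lexicographically. For a chart $\varphi$, let $\Gamma_k(\varphi)\subset\ZZ^n_{\geq0}$ be the set of exponents of the lowest monomials of the nonzero elements of $\overline{H_k(\varphi)}$.

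\begin{lemma}\label{slope}
If $b(\varphi)\geq b_0$, then
$$\liminf_{k\to\infty}\frac1{kN_k}\sum_{\alpha\in\Gamma_k(\varphi)}|\alpha|\geq\frac{n+d-1}{n+1}.$$
\end{lemma}

\begin{proof}
Write $\Gamma_k=\Gamma_k(\varphi)$. We have $\#\Gamma_k=N_k$ and $\Gamma_k+\Gamma_l\subset\Gamma_{k+l}$. The set $\Gamma_1$ contains $0$, because $\overline{\varphi(0)}\neq0$. It also contains $b(\varphi)$ points with $|\alpha|\geq2$.

Let $G\subset\ZZ^n$ be the group generated by all the $\Gamma_k$. If $G$ has rank less than $n$, then for each $c>0$ only $O(k^{n-1})$ points of $\Gamma_k$ satisfy $|\alpha|\leq ck$. In that case the limit is infinite.

Otherwise $G$ has finite index $j$. Let $\Delta$ be the closure of $\bigcup_k\Gamma_k/k$, a convex set with nonempty interior. By the approximation theorem for semigroups \cite[Theorem 1.6]{KK}, if $Q$ is a compact subset of the interior of $\Delta$, then $G\cap kQ\subset\Gamma_k$ for large $k$. Thus $\Vol(\Delta)\leq jd/n!$, and so $\Delta$ is bounded. Since also $\Gamma_k\subset G\cap k\Delta$, we find that $\Vol(\Delta)=jd/n!$ and that $\Gamma_k/k$ equidistributes in $\Delta$. Now apply Lemma \ref{convex}.
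\end{proof}

\subsection{Shrinking a chart}

\begin{proposition}\label{reduce}
If \eqref{goal} holds for all charts of corank less than $b_0$, then it holds for all charts.
\end{proposition}

\begin{proof}
Let $\varphi$ be a chart. For rational $s\geq0$, put $\varphi_s(z)=\varphi(t^sz)$. This is a chart with the same center, and $A(\varphi_s)=A(\varphi)+ns$.

Passing from $\varphi$ to $\varphi_s$ multiplies the minor indexed by a set $I$ of exponents by $t^{s\sum_I|\alpha|}$. Hence $S(\varphi_s)$ is nondecreasing in $s$. The set $I=\Gamma_k(\varphi_s)$ attains the minimum defining $W_k(\varphi_s)$, since the corresponding minor of the reductions is triangular in a suitable basis. Therefore
$$W_k(\varphi)\leq W_k(\varphi_s)-s\sum_{\alpha\in\Gamma_k(\varphi_s)}|\alpha|.$$
If $b(\varphi_s)\geq b_0$, Lemma \ref{slope} gives
\begin{equation}\label{flow}
(n+1)S(\varphi)\leq(n+1)S(\varphi_s)-(n+d-1)s.
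\end{equation}
This inequality is also trivially true for $s=0$.

Choose linear forms $\ell_0,\dots,\ell_n$ over $K$ such that $\ell_0(\varphi)=1$ and $\ell_i(\varphi)=z_i$ modulo terms of degree at least two. For large $s$, the series $\ell_0(\varphi_s)$ and $t^{-s}\ell_i(\varphi_s)$ lie in $\cB^\circ$ and reduce to $1$ and $z_i$. So $b(\varphi_s)=1$ for large $s$. Let $s_*$ be the infimum of all $s$ with $b(\varphi_s)<b_0$.

There are rational numbers $s\leq s_*\leq s'$, arbitrarily close to each other, such that \eqref{flow} holds for $s$ and $b(\varphi_{s'})<b_0$. Put $c=1+(d-1)/(n+\epsilon(\varphi))$, so that $cn\leq n+d-1$. Using $S(\varphi_s)\leq S(\varphi_{s'})$ and \eqref{goal} for $\varphi_{s'}$, we get
\begin{align*}
(n+1)S(\varphi)&\leq c\,(A(\varphi)+ns')-(n+d-1)s\\
&\leq cA(\varphi)+(n+d-1)(s'-s).
\end{align*}
Now let $s'-s\to0$.
\end{proof}

\bigskip

\section{Charts of bounded corank}

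\subsection{Equations of degree less than $d$}

The next lemma says that a bounded number of equations of degree less than $d$ cannot force $f$ to be small.

\begin{lemma}\label{forms}
Let $f\in\cO[x_1,\dots,x_N]$ be a form of degree $d$ whose reduction defines a smooth hypersurface. Let $w_1\leq\dots\leq w_N$ be rational numbers and let $\Lambda=\bigoplus t^{w_i}\cO\subset K^N$. Let $g_1,\dots,g_M$ be forms over $K$ with degrees between $1$ and $d-1$, and put $\rho=(3Md)^d$. Then for every $i$ with $\rho\leq i\leq N$ there is $p\in\Lambda$ such that
$$g_1(p)=\dots=g_M(p)=0,\qquad v(f(p))\leq(d-1)w_i+w_{N+\rho-i}.$$
\end{lemma}

\begin{proof}
Put $j=N+\rho-i$. Let $U$ and $U'$ be the subspaces of $\CC^N$ spanned by the first $i$ and the first $j$ coordinate vectors. Let $B$ be the symmetric $d$-linear form with $B(x,\dots,x)=f(x)$. Put
$$m=3M,\qquad l=dm,\qquad J=\binom{l+d-2}{d-1}.$$
Then $\rho=l^d\geq(m+1)J$. We consider tuples $(p_1,\dots,p_l;q_1,\dots,q_m)\in U^l\times (U')^m$. Let $\cY$ be the cone of tuples such that
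$$\bar B(p_{a_1},\dots,p_{a_{d-1}},q_c)=0\quad\text{for all }a_1,\dots,a_{d-1}\text{ and }c.$$

\medskip
\noindent{\it Step 1.} We claim that $\cY$ has codimension at least $mJ$.

Let $Z\subset U$ be the cone where $\partial_1\bar f,\dots,\partial_j\bar f$ vanish. By smoothness, the remaining $N-j=i-\rho$ partial derivatives cut $Z$ down to the origin. So $Z$ has codimension at least $\rho$ in $U$.

The $J$ monomials $\alpha$ of degree $d-1$ in $l$ variables give linear forms $\bar B(p^\alpha,\cdot)$ on $U'$, where $p^\alpha$ lists each $p_a$ exactly $\alpha_a$ times. For $\lambda\in\CC^J\setminus\{0\}$, let $Z_\lambda\subset U^l$ be the cone where $\sum\lambda_\alpha\bar B(p^\alpha,\cdot)$ vanishes on $U'$. Choose $s\in\CC^l$ with $\sum\lambda_\alpha s^\alpha\neq0$. The linear subspace $\{(s_1x,\dots,s_lx)\mid x\in U\}$ meets $Z_\lambda$ in a copy of $Z$. Hence $Z_\lambda$ has codimension at least $\rho$.

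It follows that the $J$ linear forms are dependent only on a set of codimension at least $\rho-J+1>mJ$. Where they are independent, they impose $J$ independent conditions on each $q_c$. This proves the claim.

\medskip
\noindent{\it Step 2.} Now take tuples over $K$, and require that $g_1,\dots,g_M$ vanish on the span of the vectors $t^{w_i}p_a$ and $t^{w_j}q_c$. This is a system of homogeneous equations in the tuple. Their number is at most
$$M\binom{l+m+d-2}{d-1}\leq M\Big(1+\frac1d\Big)^{d-1}J<mJ.$$
By Step 1 there is a complex linear subspace $\Pi$ of dimension $mJ$ with $\Pi\cap\cY=\{0\}$. The system has a nonzero solution in $\Pi\otimes K$. Scale it to have entries in $\cO$ and nonzero reduction. The reduction is not in $\cY$, so some $B(p_{a_1},\dots,p_{a_{d-1}},q_c)$ is a unit.

The $d$ vectors $t^{w_i}p_{a_1},\dots,t^{w_i}p_{a_{d-1}},t^{w_j}q_c$ lie in $\Lambda$, and the value of $B$ on them has valuation $(d-1)w_i+w_j$. By the polarization identity, this value is a rational linear combination of the values of $f$ at the sums of subsets of these vectors. One of these sums is the required $p$.
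\end{proof}

\subsection{An osculating line}

For the rest of this section we assume that $n\geq e^{15d^3}$, and we fix a chart $\varphi$ of corank $b<b_0$. Put $M=\lfloor db_0\rfloor$ and $\rho=(3Md)^d$. Since $16d^5(3d^2)^d\leq e^{d^3}$ for $d\geq3$, we have
\begin{equation}\label{nlarge}
n\geq16d^5\rho.
\end{equation}

By the theory of elementary divisors, we can change the coordinates $x$ by an element of $GL_N(\cO)$ so that the series $t^{-w_i}x_i(\varphi)$ are orthonormal, for some rational numbers $w_1\leq\dots\leq w_N$. Here $w_1=0$, because $\varphi$ has entries in $\cB^\circ$ and nonzero reduction. Put
$$|w|=\sum w_i,\qquad\Lambda=\bigoplus t^{w_i}\cO\subset\cO^N.$$
All Taylor coefficients of $\varphi$ lie in $\Lambda$. Every basis of the dual lattice $\Lambda^\vee$ pulls back under $\varphi$ to an orthonormal tuple.

Let $P=\varphi(0)$, and choose $y_0\in\Lambda^\vee$ with $y_0(P)=1$. Dividing $\varphi$ by the unit $y_0(\varphi)$, we may assume that $y_0(\varphi)=1$.

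\begin{lemma}\label{line}
After a substitution in $z$, there is a vector $p$, primitive in $\Lambda$, with $y_0(p)=0$ and
\begin{equation}\label{contact}
\varphi(s,0,\dots,0)\equiv P+sp\pmod{s^d},
\end{equation}
such that $\theta=v(f(p))/d$ satisfies
\begin{equation}\label{level}
0\leq d\theta\leq(d-1)w_i+w_{N+\rho-i}\qquad(\rho\leq i\leq N).
\end{equation}
\end{lemma}

\begin{proof}
Complete $y_0$ to a basis $y_0,\dots,y_{n+1}$ of $\Lambda^\vee$ with $y_i(P)=0$ for $i\geq1$. The linear parts of the series $\overline{y_i(\varphi)}$ span a space of dimension $n'=n+1-b$. After reordering the $y_i$ and substituting in $z$, we may assume that $y_i(\varphi)=z_i$ for $1\leq i\leq n'$.

For $p\in K^N$, put $\zeta(p)=(y_1(p),\dots,y_{n'}(p),0,\dots,0)\in K^n$. Consider the conditions
$$y_0(p)=0,\qquad y_j\big(\varphi(s\zeta(p))\big)\equiv s\,y_j(p)\pmod{s^d}\quad(n'<j\leq n+1).$$
The coefficient of $s^e$ is a form of degree $e$ in $p$. So these are $1+b(d-1)\leq M$ homogeneous equations with degrees between $1$ and $d-1$. Every solution satisfies $\varphi(s\zeta(p))\equiv P+sp$ modulo $s^d$.

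Apply Lemma \ref{forms} for each $i$, and keep the solution with the least value of $v(f(p))$. Rescale it to be primitive in $\Lambda$, which does not increase $v(f(p))$. Then \eqref{level} holds, the first inequality because $\Lambda\subset\cO^N$.

Finally, $p$ is the image of $\zeta(p)$ under the derivative of $\varphi$ at $0$, which maps $\cO^n$ into $\Lambda$. So $\zeta(p)$ is primitive in $\cO^n$, and a linear substitution makes it the first coordinate vector.
\end{proof}

Complete $P,p$ to a basis $P,p,e_1,\dots,e_n$ of $\Lambda$ with $y_0(e_j)=0$, and let $y_0,y,\eta_1,\dots,\eta_n$ be the dual basis. By \eqref{contact}, $f(P+sp)=f(p)s^d$. In other words,
\begin{equation}\label{monic}
f=f(p)y^d+g,\qquad g\in(\eta_1,\dots,\eta_n).
\end{equation}

Give $z_1$ weight $1$, and give $z_2,\dots,z_n$ weight $d$. By \eqref{contact}, $y(\varphi)$ equals $z_1$ plus terms of higher weight, and
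$$\eta_j(\varphi)=c_{j1}z_1^d+\sum_{l=2}^nc_{jl}z_l+(\text{terms of weight}>d),\qquad c_{jl}\in\cO.$$

\begin{lemma}\label{Aformula}
The matrix $c=(c_{jl})$ is invertible over $K$, and
$$A(\varphi)=|w|-d\theta+v(\det c).$$
\end{lemma}

\begin{proof}
Put $\xi=\sum_jc_{j1}e_j$. By \eqref{monic}, the coefficient of $z_1^d$ in the identity $f(\varphi)=0$ gives $df_P(\xi)=-f(p)$. We have $\partial_1\varphi(0)=p$, and $\partial_l\varphi(0)\equiv\sum_jc_{jl}e_j$ modulo $p$ for $l\geq2$. So the left side of \eqref{defA} equals $\pm\det c\cdot\det(P,p,e_1,\dots,e_n)$. The last determinant has valuation $|w|$, and the right side of \eqref{defA} is $-af(p)\neq0$.
\end{proof}

Let $0\leq a_1\leq\dots\leq a_n$ be the valuations of the elementary divisors of $c$, and put $\tau=a_n$. After changing $\eta_1,\dots,\eta_n$ by an element of $GL_n(\cO)$, we have
\begin{equation}\label{eta}
\eta_j(\varphi)=t^{a_j}Z_j+(\text{terms of weight}>d),
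\end{equation}
where $Z_1,\dots,Z_n$ is an $\cO$-basis of the span of $z_1^d,z_2,\dots,z_n$.

By \eqref{monic}, the monomials
$$m_{i,\alpha}=y_0^{k-i-|\alpha|}y^i\eta^\alpha,\qquad0\leq i<d,\quad i+|\alpha|\leq k,$$
form a basis $\mathbf m_k$ of $H_k\otimes K$. Their pullbacks lie in $\cB^\circ$ and satisfy
\begin{equation}\label{initial}
m_{i,\alpha}(\varphi)=t^{\langle a,\alpha\rangle}z_1^iZ^\alpha+(\text{terms of weight}>i+d|\alpha|).
\end{equation}
We call $i+d|\alpha|$ the weight of $m_{i,\alpha}$. It determines both $i$ and $|\alpha|$. The polynomials $z_1^iZ^\alpha$ of a given weight form an $\cO$-basis of the part of $\cO[z]$ of that weight.

\subsection{The determinant estimate}

\begin{proposition}\label{key}
We have
$$(n+1)S(\varphi)\leq A(\varphi)+(d-1)\theta-\frac{\tau}{16d}.$$
\end{proposition}

\begin{proof}
We first compare $\mathbf m_k$ with an integral basis, and then estimate $W(\mathbf m_k(\varphi))$. Put $\nu_k=kN_k/(n+1)$, which is asymptotic to $dk^{n+1}/(n+1)!$.

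\medskip
\noindent{\it Step 1.} Let $D_k=\dim K[x]_k$. Let $\mathbf y_k$ be the basis of $K[x]_k$ formed by all monomials in $y_0,y,\eta$. Its determinant relative to the monomials in $x$ has valuation $-kD_k|w|/N$.

By \eqref{monic}, the basis $(f\mathbf y_{k-d},\mathbf m_k)$ of $K[x]_k$ has determinant $\pm f(p)^{D_{k-d}}$ relative to $\mathbf y_k$. On the other hand, $f$ times the monomials of degree $k-d$ in $x$, together with lifts of an $\cO$-basis of $H_k\otimes\cO$, form an $\cO$-basis of $\cO[x]_k$. Comparing determinants, we get
\begin{align}
W(\mathbf m_k(\varphi))-W_k(\varphi)&=d\theta D_{k-d}-\frac{kD_k-(k-d)D_{k-d}}{N}|w|\notag\\
&=(\theta-|w|)\nu_k+o(\nu_k).\label{step1}
\end{align}

\medskip
\noindent{\it Step 2.} Let $T$ be the projection of $H_k(\varphi)$ onto the space spanned by those monomials in $z$ whose weight is the weight of some member of $\mathbf m_k$. All these weights are at most $dk$. By \eqref{initial}, the matrix of $T$ in the basis $\mathbf m_k(\varphi)$ is square and block triangular. Its determinant has valuation
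$$\sum_{i,\alpha}\langle a,\alpha\rangle=v(\det c)\,\nu_k+o(\nu_k).$$
In an orthonormal basis of $H_k(\varphi)$, the matrix of $T$ has entries in $\cO$. Let $\gamma_1,\dots,\gamma_{N_k}\geq0$ be the valuations of its elementary divisors. By \eqref{Wdet},
\begin{equation}\label{step2}
W(\mathbf m_k(\varphi))=v(\det c)\,\nu_k-\sum_i\gamma_i+o(\nu_k).
\end{equation}

\medskip
\noindent{\it Step 3.} We bound $\sum\gamma_i$ from below. Put $q=\lfloor k/n\rfloor$ and $q'=\lfloor q/2\rfloor$. Let $U\subset H_{k-q}(\varphi)$ be spanned by the pullbacks of the members of $\mathbf m_{k-q}$ with $d|\alpha|\geq d(k-q)-q'$. We claim that
\begin{equation}\label{gain}
v(T\psi)\geq v(\psi)+\tau q/2\qquad\text{for all }\psi\in\eta_n(\varphi)^q\,U.
\end{equation}
Write $\psi=\eta_n(\varphi)^q\psi_1$, and scale so that $v(\psi_1)=0$. Since $\eta_n$ belongs to a basis of $\Lambda^\vee$, we have $v(\eta_n(\varphi))=0$, and hence $v(\psi)=0$.

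By \eqref{eta}, $\eta_n(\varphi)=t^\tau Z_n+\chi$, where $\chi\in\cB^\circ$ has only terms of weight at least $d+1$. The product $(t^\tau Z_n)^{q-j}\chi^j\psi_1$ has only terms of weight at least $dk+j-q'$. So it does not contribute to $T\psi$ if $j>q'$. If $j\leq q'$, its valuation is at least $\tau q/2$. This proves \eqref{gain}.

Choose bases in which $T$ is diagonal. By \eqref{gain}, the space $\eta_n(\varphi)^qU$ meets the span of the basis vectors with $\gamma_i<\tau q/2$ only in $0$. So at least $\dim U$ of the $\gamma_i$ are at least $\tau q/2$. Counting monomials,
\begin{align*}
\lim_{k\to\infty}\frac{\dim U}{N_k}&=\Big(1-\frac1n\Big)^n-\Big(1-\frac1n-\frac1{2dn}\Big)^n\\
&\geq\frac1{2d}\Big(1-\frac7{6n}\Big)^{n-1}\geq\frac1{8d}.
\end{align*}
Therefore $\sum\gamma_i\geq\tau\nu_k/(16d)-o(\nu_k)$.

\medskip
Combining this with \eqref{step1} and \eqref{step2} gives
$$(n+1)S(\varphi)\leq v(\det c)+|w|-\theta-\frac\tau{16d}.$$
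The proposition now follows from Lemma \ref{Aformula}.
\end{proof}

\subsection{The weight estimate}

It remains to bound $\theta$ in terms of $A(\varphi)$. Let $v_\Lambda(f)$ be the least valuation of a coefficient of $f$, written as a polynomial in a basis of $\Lambda^\vee$. It does not depend on the basis. Put
$$\mu=d\theta-v_\Lambda(f)\geq0.$$

\begin{lemma}\label{mu}
We have $\mu\leq d^3\tau$.
\end{lemma}

\begin{proof}
In \eqref{monic}, write $g=\sum g_{i,\alpha}m_{i,\alpha}$, a combination of members of $\mathbf m_d$ with $|\alpha|\geq1$. The series $g(\varphi)=-f(p)y(\varphi)^d$ has valuation $d\theta$.

Fix a weight $e$. Let $\kappa_e$ be the minimum of $d\theta$ and the valuations of all $g_{i,\alpha}$ of weight less than $e$. Taking the part of weight $e$ of $g(\varphi)$ and using \eqref{initial}, we find
$$v\Big(\sum_{i+d|\alpha|=e}g_{i,\alpha}t^{\langle a,\alpha\rangle}z_1^iZ^\alpha\Big)\geq\kappa_e.$$
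Since the $z_1^iZ^\alpha$ are orthonormal and $\langle a,\alpha\rangle\leq d\tau$, every $g_{i,\alpha}$ of weight $e$ has valuation at least $\kappa_e-d\tau$. There are at most $d^2$ weights. By induction, all coefficients of $f$ have valuation at least $d\theta-d^3\tau$.
\end{proof}

\begin{lemma}\label{weights}
We have $|w|\geq(n+d+\epsilon(\varphi))\,\theta-\rho\mu$.
\end{lemma}

\begin{proof}
If a monomial $x^\alpha$ occurs in $\bar f$, then its coefficient in $f$ is a unit. Using the basis $t^{-w_i}x_i$ of $\Lambda^\vee$, we see that
\begin{equation}\label{monomial}
\langle w,\alpha\rangle\geq d\theta-\mu.
\end{equation}
Put $u_i=\theta-w_i$ and $\xi_i=w_{N+1-i}-\theta$. Then $u_1=\theta\geq0$, and
$$|w|-N\theta=\sum\xi_i^+-\sum u_i^+.$$

\medskip
\noindent{\it Step 1.} Let $1\leq i\leq N$. The $i-1$ derivatives $\partial_j\bar f$ with $j>N+1-i$ have a nontrivial common zero in the span of the first $i$ coordinate vectors. By smoothness, some $\partial_j\bar f$ with $j\leq N+1-i$ does not vanish there. So $\bar f$ contains $x_j$ times a monomial of degree $d-1$ in $x_1,\dots,x_i$. By \eqref{monomial},
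\begin{equation}\label{first}
(d-1)u_i\leq\xi_i+\mu\qquad(1\leq i\leq N).
\end{equation}
In the same notation, \eqref{level} reads
\begin{equation}\label{second}
(d-1)u_i\leq\xi_{i+1-\rho}\qquad(\rho\leq i\leq N).
\end{equation}
We use \eqref{first} for $i\leq\rho+1$ and \eqref{second} for $i\geq\rho+2$. Since $d-1\geq2$, this gives
$$\xi_1^+-u_1^+\geq(d-2)\theta-\mu,$$
$$\sum_{i=2}^{\rho+1}u_i^+\leq\frac12\sum_{j\geq2}\xi_j^++\frac{\rho\mu}2,\qquad\sum_{i\geq\rho+2}u_i^+\leq\frac12\sum_{j\geq3}\xi_j^+.$$
Adding these and using $N=n+2$, we obtain
\begin{equation}\label{sum}
|w|\geq(n+d)\theta+\frac12\xi_2^+-\Big(1+\frac\rho2\Big)\mu.
\end{equation}
This proves the lemma when $\epsilon(\varphi)=0$.

\medskip
\noindent{\it Step 2.} Suppose that the center of $\varphi$ is not an Eckardt point. We claim that $\xi_2\geq\theta/d-\mu$. If $w_2=0$, this follows from \eqref{first} with $i=2$.

If $w_2>0$, the center is $[1:0:\dots:0]$, because $P\in\Lambda$. The hyperplane section $\{x_N=0\}$ is not a cone with this vertex. So $\bar f$ contains a monomial in $x_1,\dots,x_{N-1}$ that is divisible by $x_1$. By \eqref{monomial}, $(d-1)w_{N-1}\geq d\theta-\mu$. That is, $\xi_2\geq(\theta-\mu)/(d-1)$, which proves the claim.

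Substituting the claim in \eqref{sum} and using $\rho\geq3$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{chartthm}}

By Proposition \ref{reduce}, we may assume that $\varphi$ has corank less than $b_0$. Write $\epsilon=\epsilon(\varphi)$. Since $v(\det c)\geq0$, Lemmas \ref{Aformula}, \ref{weights} and \ref{mu} give
$$A(\varphi)\geq|w|-d\theta\geq(n+\epsilon)\theta-\rho d^3\tau.$$
We substitute the resulting bound for $\theta$ in Proposition \ref{key}:
$$(n+1)S(\varphi)\leq\Big(1+\frac{d-1}{n+\epsilon}\Big)A(\varphi)+\Big(\frac{d^4\rho}{n}-\frac1{16d}\Big)\tau.$$
The last term is at most zero by \eqref{nlarge}. \qed

\bigskip

\section{Eckardt points and the Moser-Trudinger inequality}

\subsection{A lower bound for $S$}

\begin{lemma}\label{sop}
Let $g_0,\dots,g_n$ be forms of positive degree with no common zero on $X$. Then every prime divisor $E$ over $X$ satisfies
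$$(n+1)S(E)\geq\sum_{i=0}^n\frac{\ord_E(g_i)}{\deg g_i}.$$
\end{lemma}

\begin{proof}
The ring $\bigoplus H_k$ is Cohen-Macaulay, so it is a finite free graded module over $\CC[g_0,\dots,g_n]$. Let $\{h_j\}$ be a homogeneous basis. The products $h_jg^\alpha$ of degree $k$ form a basis of $H_k$. The average of $\alpha_i$ over this basis is $k/((n+1)\deg g_i)+o(k)$. The lemma follows from the definition of $S(E)$.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}

Let $E$ be a prime divisor over $X$ whose center contains $x$. By Lemma \ref{divisor} and Theorem \ref{chartthm},
$$\frac{A(E)}{S(E)}\geq\frac{n(n+1)}{n+d-1}.$$
The set of Eckardt points is closed. So if $x$ is not an Eckardt point, neither is a general point of the center of $E$. The chart of Lemma \ref{divisor} then has $\epsilon(\varphi)=1/(2d)$, and Theorem \ref{chartthm} gives (2).

Now let $x$ be an Eckardt point. We can choose coordinates so that $x=[1:0:\dots:0]$ and
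$$f=x_Nf'+f''(x_2,\dots,x_{N-1}),$$
where $f''$ contains the monomial $x_2^d$. By smoothness, $f'(x)\neq0$. Let $E$ be the exceptional divisor of the blow-up of $x$. Then $A(E)=n$ and $\ord_E(x_N)\geq d$. The forms $x_1,x_3,\dots,x_N$ have no common zero on $X$. Lemma \ref{sop} gives $(n+1)S(E)\geq n-1+d$, which proves (1).

The last assertion follows because $\delta(X,L)=\inf_x\delta_x(X,L)$. \qed

\subsection{Proof of Theorem \ref{main2}}

We have $-K_X=(n+2-d)L$, so $\delta(X)=\delta(X,L)/(n+2-d)$. By Theorem \ref{main1}, $\delta(X)\geq\beta_{n,d}$, with equality if and only if $X$ has an Eckardt point.

The inequality in Theorem \ref{main2} says that $F_{\omega,\beta}$ is bounded below. By the equality of the analytic and algebraic thresholds \cite{Z}, it holds for $\beta<\delta(X)$ and fails for $\beta>\delta(X)$. Finally, if $\zeta^d=-1$, then $[1:\zeta:0:\dots:0]$ is an Eckardt point of the Fermat hypersurface. \qed

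\subsection{Proof of Proposition \ref{upper}}

Let $x=[1:0:\dots:0]$ be a general point of $X$. Write $f=\sum_{i=1}^dx_1^{d-i}q_i$, where $q_i$ is a form of degree $i$ in $x_2,\dots,x_N$. The locus $\{q_1=\dots=q_d=0\}\subset\PP^n$ parametrizes the lines on $X$ through $x$. These lines are free \cite[II.3.11]{Ko}, so the locus has dimension $n-d$.

For $1\leq j<d$, put $g_j=\sum_{i\leq j}x_1^{j-i}q_i$. This form has degree $j$ and vanishes on $X$ to order at least $j+1$ at $x$. Take the forms $x_1,g_1,\dots,g_{d-1}$ together with $n-d+1$ general linear forms in $x_2,\dots,x_N$. They have no common zero on $X$. For the blow-up $E$ of $x$, Lemma \ref{sop} gives
$$(n+1)S(E)\geq\sum_{j=1}^{d-1}\frac{j+1}j+(n-d+1)=n+\sigma_d.$$
Since $A(E)=n$, the proposition follows. \qed

\bigskip

\section{Discussions}

The lower bound on $n$ has two main sources. One is the constant $b_0$ in Lemma \ref{convex}, and the other is the exponent $d$ in Lemma \ref{forms}. We have not tried to optimize either. Better constants alone would not give Conjecture \ref{conj}, because the construction of the osculating line needs more variables than equations.

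For fixed $d$ and large $n$, Theorem \ref{main1} and Proposition \ref{upper} confine the threshold of every smooth hypersurface to an interval of bounded length:
$$\sigma_d-o(1)\leq n+1-\delta(X,L)\leq d-1.$$
Hypersurfaces with an Eckardt point approach the upper end. We expect general hypersurfaces to approach the lower end.

\begin{conjecture}
Fix $d\geq3$, and let $X\subset\PP^{n+1}$ be a general hypersurface of degree $d$. Then $n+1-\delta(X,L)\to\sigma_d$ as $n\to\infty$.
\end{conjecture}

The reduction to bounded corank uses little about the equation of $X$, and the osculating line has a natural analogue in higher codimension. This suggests the following extension, which we have not proved.

\begin{conjecture}
Let $X$ be a smooth complete intersection of multidegree $(d_1,\dots,d_c)$, and put $\kappa=\sum(d_j-1)$. If the dimension $n$ is large compared with $\kappa$, then $\delta(X,\cO(1))\geq n(n+1)/(n+\kappa)$.
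\end{conjecture}

\bigskip

\end{document}
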